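\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Leb}{\operatorname{Leb}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Circle skew products without domination]{Spectral gap and quenched mixing for circle skew products without domination}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C30 (primary), 37D25, 37H15, 47B80 (secondary)}
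\keywords{Transfer operator, skew product, random perturbation, decay of correlations, Anderson localization}

\begin{abstract}
We study $C^2$ skew products of circle diffeomorphisms over expanding circle maps, with no domination between base and fiber. Every such map has an invariant $C^1$ curve with nonpositive fiber exponent, or is semiconjugate to an extension by rotations, or has a transfer operator with a spectral gap. The last case holds on an open and dense set. It gives finitely many physical measures and exponential mixing up to a period. When there is a single mixing measure, it also gives exponential decay of quenched correlations under arbitrary small fibered perturbations. As an application, we prove Anderson localization for the Schr\"odinger operators generated by the doubling map, for every nonconstant $C^2$ sampling function and at every nonzero coupling.
\end{abstract}

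\maketitle

\section*{Introduction}

Let $f$ be a smooth map of a compact manifold. An invariant probability measure is called \emph{physical} if its basin, the set of points whose empirical measures converge to it, has positive volume. One would like to know whether finitely many physical measures describe almost every orbit, how fast their correlations decay, and whether the answers survive noise. All three questions can be approached by finding a Banach space on which the transfer operator has a \emph{spectral gap}, meaning that outside a disc of radius less than one its spectrum consists of finitely many eigenvalues of finite multiplicity.

The basic models with a nonhyperbolic direction are the skew products
\begin{equation}\label{eq:model}
f(x,y)=(T(x),g_x(y)),\qquad (x,y)\in\T^2=\Sone\times\Sone,
\end{equation}
where $T$ is expanding and the $g_x$ are diffeomorphisms. The case of rotations $g_x$ is well understood through the work of Dolgopyat~\cite{D02}, Faure~\cite{Faure}, and Butterley and Eslami~\cite{BE}. In that case Nakano and Wittsten~\cite{NW} proved that the gap and the exponential decay of correlations persist under small quenched perturbations. Their hypothesis, partial captivity, is generic~\cite{NTW}.

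For general $g_x$, the theory has been built on \emph{domination}: some iterate is required to expand the base more than the fiber at every point. This makes $f$ partially hyperbolic. In that setting Tsujii~\cite{Tsujii} proved generic finiteness of physical measures. Viana and Yang~\cite{VY13} used the invariance principle of Avila and Viana~\cite{AV} to obtain a dichotomy between rotations and mostly contracting centers, and Dolgopyat~\cite{D00} proved exponential mixing in the mostly contracting case. Spectral results under pinching conditions are due to Castorrini and Liverani~\cite{CL} and Castorrini and Fernando~\cite{CF}. See also Alves and Bahsoun~\cite{AB} for nonuniformly contracting fibers. Domination supplies an invariant cone field and unstable curves of uniform size. It is lost, robustly, as soon as one periodic orbit expands the fiber more than the base.

The same obstacle appears in spectral theory. A Schr\"odinger operator with potential $V(T^nx)$ gives rise, at each energy, to a map \eqref{eq:model} with projective fiber maps. Chulaevsky and Spencer~\cite{CS} studied the Lyapunov exponent at weak coupling, and Bourgain and Schlag~\cite{BS} proved localization there, away from the band edges and the band center. At arbitrary coupling, the exponent is positive for almost every energy by Damanik and Killip~\cite{DK}, and off a discrete set by Avila, Damanik and Zhang~\cite{ADZ1}. The large deviation estimates and localization of~\cite{ADZ2}, however, require the potential to be small or locally constant. To our knowledge, localization at all couplings has remained open even for $T(x)=2x$ and $V$ a multiple of $\cos2\pi x$.

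In this paper we remove domination. We show that a $C^2$ map \eqref{eq:model} satisfies a condition that we call \emph{backward contraction}, unless it has one of two rigid structures (Theorem~\ref{thm:tri}). The condition is open and dense (Theorem~\ref{thm:generic}). It implies a spectral gap (Theorem~\ref{thm:gap}) and, in the mixing case, quenched exponential decay with constants independent of the noise (Theorem~\ref{thm:quenched}). It also yields Anderson localization for every nonconstant $C^2$ function $V$ (Theorem~\ref{thm:AL}).

The method is to follow random \emph{backward} orbits. They form a Markov chain on $\T^2$ whether or not $f$ is dominated. We prove that a stationary measure along which this chain does not contract must be one of the rigid structures. We then let the transfer operator act on the masses of arcs in the fibers, which turns contraction of the chain into a Lasota--Yorke inequality. Several ingredients come from the theory of independent random maps. These are the compactness argument of Furstenberg and Kifer~\cite{FK}, the use of small H\"older exponents by Le Page~\cite{LP}, and the duality between stationary measures on the circle and the inverse walk, as in~\cite{DKN}. Malicet~\cite{Malicet} proved the analogue of our alternative for independent circle maps; see also~\cite{BM}. Viana and Yang~\cite{VY19} exploited noninvertibility of the base in a related way for linear cocycles.

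Section~\ref{sec:results} states the results and derives the quenched estimates from the gap. Section~\ref{sec:gap} proves the gap. Section~\ref{sec:analysis} analyzes the backward contraction condition, and Section~\ref{sec:AL} treats Schr\"odinger operators.

\section{Skew products with circle fibers}\label{sec:results}

\subsection{The model}
Let $\Sone=\R/\Z$. Let $\mathscr S$ be the set of $C^2$ maps \eqref{eq:model} such that $\lambda=\min T'>1$ and each $g_x$ is an orientation preserving diffeomorphism of $\Sone$. The map $T$ has a unique absolutely continuous invariant probability measure $m=\varrho\,dx$, and $\varrho$ is positive and Lipschitz. Write $f^n(x,y)=(T^nx,g_x^{(n)}(y))$. For $w=(x,y)$ put
\[
J_n(w)=(T^n)'(x),\qquad D_n(w)=(g_x^{(n)})'(y),\qquad \varphi=\log D_1 .
\]
The \emph{fiber exponent} of an invariant measure is the integral of $\varphi$. If $q$ is a periodic point of $T$ of period $\ell$, we call $g_q^{(\ell)}$ the \emph{return map} over $q$.

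\subsection{Backward contraction}
For $0\le t\le1$ let
\[
K_n(t)=\sup_{z\in\T^2}\ \sum_{w\in f^{-n}(z)}\frac{1}{J_n(w)D_n(w)^t}.
\]
This sequence is submultiplicative in $n$, and $K_n(0)$ is bounded by the usual distortion estimate for $T$.

\begin{dfn}\label{def:bc}
A map $f\in\mathscr S$ is \emph{backward contracting} if $K_n(t)<1$ for some $n\ge1$ and $0<t<1$.
\end{dfn}

This is a $C^1$ open condition on $\mathscr S$, and it implies that $K_n(t)\to0$ exponentially.

\begin{thm}\label{thm:tri}
Every $f\in\mathscr S$ has at least one of the following properties.
\begin{enumerate}
\item[(a)] There is a nonempty compact $C^1$ curve $\Gamma\subset\T^2$, without boundary, possibly disconnected and transverse to the fibers, whose slices $\Gamma_x$ satisfy
\[
g_x(\Gamma_x)=\Gamma_{Tx}\ \text{ for all }x,\qquad \int\sum_{y\in\Gamma_x}\varphi(x,y)\,dm(x)\le0.
\]
\item[(b)] There is a weakly continuous family $(\eta_x)_{x\in\Sone}$ of nonatomic probability measures on $\Sone$ with $(g_x)_*\eta_x=\eta_{Tx}$ for all $x$.
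\item[(c)] The map $f$ is backward contracting.
\end{enumerate}
\end{thm}

In case (b), the map $(x,y)\mapsto(x,\eta_x([0,y]))$ is a continuous semiconjugacy to an extension by rotations. The maps of~\cite{Faure,NW} thus belong to case (b), and the results below concern the complementary situation.

\begin{thm}\label{thm:generic}
Let $2\le r\le\infty$ and let $T$ be of class $C^r$. Among the $C^r$ maps in $\mathscr S$ with base $T$, the backward contracting ones form a $C^1$ open and $C^r$ dense set.
\end{thm}

\subsection{The transfer operator}
Let $Z$ be the compact space of arcs in the fibers,
\[
Z=\{(x,y,y')\in\Sone\times\R^2:0\le y'-y\le1\}\,/\,(x,y,y')\sim(x,y+1,y'+1),
\]
with the distance induced by the maximum norm. We also write its elements as $(x,I)$. Fix $t$ as in Definition~\ref{def:bc}. Let $\B$ be the space of $t$-H\"older functions $u:Z\to\C$ that are additive:
\[
u(x,y,y')+u(x,y',y'')=u(x,y,y''),\qquad y\le y'\le y''\le y+1 .
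\]
Put $|u|=\sup_Z|u(\cdot)|$ and $\|u\|=|u|+[u]_t$, where $[u]_t$ is the H\"older seminorm. The unit ball of $\B$ is compact for $|\cdot|$.

One should think of $u(x,I)$ as the mass of the arc $I$ in the fiber over $x$. Accordingly, for $\phi\in C^1(\T^2)$ we define
\[
(\phi u)(x,y,y')=\phi(x,y')u(x,y,y')-\int_y^{y'}\partial_y\phi(x,s)\,u(x,y,s)\,ds
\]
and $\langle u,\phi\rangle=\int(\phi u)(x,0,1)\,dx$. Then
\begin{equation}\label{eq:mult}
|\langle u,\phi\rangle|\le C|u|\,\|\phi\|_{C^1},\qquad \|\phi u\|\le C\|\phi\|_{C^2}\|u\| .
\end{equation}
The pairing identifies $\B$ with a space of distributions on $\T^2$. A smooth density $\phi$ corresponds to the function $\int_I\phi(x,y)\,dy$. By convolution, smooth densities are dense in $\B$ for $|\cdot|$. The transfer operator
\begin{equation}\label{eq:L}
(\cL_fu)(x,I)=\sum_{T(x')=x}\frac{u(x',g_{x'}^{-1}I)}{T'(x')}
\end{equation}
is bounded on $\B$. A change of variables gives $\langle\cL_fu,\phi\rangle=\langle u,\phi\circ f\rangle$, so $\cL_f$ acts on measures by pushforward.

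\subsection{Spectral properties}

\begin{thm}\label{thm:gap}
Let $f\in\mathscr S$ be backward contracting. There are a $C^2$ neighborhood $\U\subset\mathscr S$ of $f$ and constants $C$ and $\vartheta<1$ such that for all $n$ and all $f_1,\dots,f_n\in\U$,
\begin{equation}\label{eq:LY}
|\cL_{f_n}\cdots\cL_{f_1}u|\le C|u|,\qquad
\|\cL_{f_n}\cdots\cL_{f_1}u\|\le C\vartheta^n\|u\|+C|u| .
\end{equation}
Moreover, there are $p\ge1$ and mutually singular $f^p$-invariant probability measures $\nu_1,\dots,\nu_k\in\B$, permuted by $f$, with the following properties.
\begin{enumerate}
\item[(i)] The operators $\cL_f^{pn}$ converge exponentially fast, in operator norm, to a projection onto the span of the $\nu_i$. Each system $(f^p,\nu_i)$ has exponential decay of correlations for H\"older observables.
\item[(ii)] Each $\nu_i$ is a physical measure of $f^p$ and satisfies $\int\log D_p\,d\nu_i<0$. Their basins cover Lebesgue almost all of $\T^2$.
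\item[(iii)] If the return map over some periodic point has irrational rotation number, then $k=1$.
\end{enumerate}
\end{thm}

The physical measures of $f$ are therefore the averages of the $\nu_i$ over the cycles of the permutation. When $k=1$ the peripheral spectrum is the simple eigenvalue $1$, and one can take $p=1$.

\subsection{Decay of quenched correlations}
We allow arbitrary sequences of perturbations. Given $(f_j)_{j\in\Z}$, write $f_j^{(n)}=f_{j+n-1}\circ\dots\circ f_j$.

\begin{thm}\label{thm:quenched}
Let $f$ be backward contracting with $k=1$. There is a $C^2$ neighborhood $\U\subset\mathscr S$ of $f$ with the following properties. For every sequence $(f_j)_{j\in\Z}$ in $\U$, the limits $\mu_j=\lim_n(f_{j-n}^{(n)})_*\Leb$ exist in $\B$. For each $0<\beta\le1$ there are $C$ and $\sigma<1$, independent of the sequence, such that
\[
\Big|\int(\psi\circ f_j^{(n)})\,\phi\,d\kappa-\int\psi\,d\mu_{j+n}\int\phi\,d\kappa\Big|
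\le C\sigma^n\|\phi\|_{C^\beta}\|\psi\|_{C^\beta}
\]
both for $\kappa=\mu_j$ and for $\kappa=\Leb$. If $(\tilde f_j)$ is another sequence in $\U$ and $\sup_jd_{C^1}(f_j,\tilde f_j)\le\delta$, then $|\mu_j-\tilde\mu_j|\le C\delta^{t/2}$.
\end{thm}

\begin{proof}
Write $\cL_j^n$ for the transfer operator of $f_j^{(n)}$. If two maps in $\U$ are $\delta$-close in $C^1$, then the corresponding arcs and weights in \eqref{eq:L} differ by $O(\delta)$. Hence $|(\cL_{f_j}-\cL_{\tilde f_j})u|\le C\delta^t\|u\|$. Telescoping and using \eqref{eq:LY}, we get
\begin{equation}\label{eq:tele}
|(\cL_j^n-\tilde\cL_j^n)u|\le Cn\delta^t\|u\|.
\end{equation}
The subspace $\B_0=\{u:\langle u,1\rangle=0\}$ is preserved by all the operators. By Theorem~\ref{thm:gap}, $\|\cL_f^nu\|\le C\sigma_0^n\|u\|$ on $\B_0$ for some $\sigma_0<1$. Let $\delta_0$ be the $C^1$ diameter of $\U$, and compare $(f_j)$ with the constant sequence $f$. For $u\in\B_0$ this gives
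\[
\|\cL_j^{2n}u\|\le C\vartheta^n\|u\|+C|\cL_j^nu|\le C(\vartheta^n+\sigma_0^n+n\delta_0^t)\|u\| .
\]
Choose $n$ large, and then shrink $\U$, so that the right side is at most $\frac12\|u\|$. It follows that $\|\cL_j^nu\|\le C\sigma_1^n\|u\|$ on $\B_0$ for all $n$, with $\sigma_1<1$.

Since $\cL_{f_i}1-1\in\B_0$, the sequence $\cL_{j-n}^n1$ is Cauchy. Its limit $\mu_j$ is a probability measure with $\|\mu_j\|\le C$ and $\cL_{f_j}\mu_j=\mu_{j+1}$. Thus
\[
\|\cL_j^nu-\langle u,1\rangle\mu_{j+n}\|\le C\sigma_1^n\|u\|,\qquad u\in\B .
\]
Taking $u=\phi\kappa$ and using \eqref{eq:mult}, we bound the correlation by $C\sigma_1^n\|\phi\|_{C^2}\|\psi\|_{C^1}$. The H\"older case follows by mollifying $\phi$ and $\psi$ at scale $\sigma_1^{n/4}$. Finally, \eqref{eq:tele} gives $|\mu_j-\tilde\mu_j|\le C(\sigma_1^n+n\delta^t)$, and we take $n$ to be a suitable multiple of $\log(1/\delta)$.
\end{proof}

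\begin{rmk}
For a random system driven by an invertible map $\theta$, take $f_j=f_{\theta^j\omega}$. The measures $\mu_\omega$ are then measurable in $\omega$, and the constants do not depend on $\omega$. In particular, the bounds can be integrated over the noise.
\end{rmk}

\subsection{Schr\"odinger operators}
Let $T$ be a $C^2$ circle map with $\min T'>1$, and let $V\in C^2(\Sone,\R)$. For $x\in\Sone$, consider on $\ell^2(\{0,1,2,\dots\})$ the operator
\[
(H_xu)(n)=u(n+1)+u(n-1)+V(T^nx)u(n),\qquad u(-1)=0 .
\]
Its transfer matrices at energy $E$ are
\[
A_E(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix},\qquad A_E^n(x)=A_E(T^{n-1}x)\cdots A_E(x),
\]
and its Lyapunov exponent is $L(E)=\lim_n\frac1n\int\log\|A_E^n\|\,dm$.

\begin{thm}\label{thm:AL}
Suppose that $V$ is not constant.
\begin{enumerate}
\item[(i)] Outside a closed countable set of energies, $L$ is positive and locally H\"older continuous.
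\item[(ii)] For Lebesgue almost every $x$, the operator $H_x$ has pure point spectrum and all its eigenfunctions decay exponentially.
\end{enumerate}
\end{thm}

\begin{rmk}
We make no claim about mixing in cases (a) and (b) of Theorem~\ref{thm:tri}. Both contain nonmixing examples, such as $g_x=\mathrm{id}$. Perturbations are always taken within $\mathscr S$. The noninvertibility of $T$ is used throughout, so Anosov bases are not covered.
\end{rmk}

\section{The proof of Theorem \ref{thm:gap}}\label{sec:gap}

\subsection{The Lasota--Yorke inequality}
The full derivative of an inverse branch is controlled by its fiber derivative, and this needs no domination. We use the operator norm associated with the maximum norm on $\R^2$.

\begin{lem}\label{lem:full}
If $f$ is backward contracting, then
\[
\sup_z\sum_{w\in f^{-n}(z)}\frac{\|Df^n(w)^{-1}\|^t}{J_n(w)}\to0\qquad\text{as }n\to\infty .
\]
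\end{lem}

\begin{proof}
Let $z=z_0,z_1,\dots,z_n=w$ be a backward orbit, with $z_j=(x_j,y_j)$. Pulling back a unit tangent vector gives $|dx_j|\le\lambda^{-j}$ and
\[
dy_j=\frac{dy_{j-1}-\partial_xg(z_j)\,dx_j}{D_1(z_j)} .
\]
Hence $\|Df^n(w)^{-1}\|\le C\sum_{j=0}^n\lambda^{-j}/D_{n-j}(w)$, where $D_0=1$. Since $(a+b)^t\le a^t+b^t$, the sum in the statement is at most
\[
C\sum_{j=0}^n\lambda^{-jt}K_j(0)K_{n-j}(t).
\]
This tends to zero, because $K_j(0)$ is bounded and $K_n(t)$ decays exponentially.
\end{proof}

Choose $N$ such that the supremum in Lemma~\ref{lem:full} is less than $1/8$ for $n=N$. Choose $\U$ so that the same bound holds with $f^N$ replaced by any $F=f_N\circ\dots\circ f_1$, $f_i\in\U$. We also require the maps in $\U$ to be uniformly bounded in $C^2$, with uniformly expanding bases and with $\partial_yg$ uniformly bounded below. By bounded distortion, the sum of $1/(T_n\circ\dots\circ T_1)'$ over the preimages of a point is bounded independently of $n$. This proves the first inequality in \eqref{eq:LY}.

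Let $\zeta=(x,y,y')$ and $\tilde\zeta$ be arcs at distance $d\le d_0$, where $d_0$ is a small constant. An inverse branch $\Phi$ of $F$ takes them to arcs at distance at most
\[
2d\max\{\|D\Phi(x,y)\|,\|D\Phi(x,y')\|\},
\]
and the two corresponding weights in \eqref{eq:L} differ by $O(d)$. Summing over the branches gives
\[
|\cL_Fu(\zeta)-\cL_Fu(\tilde\zeta)|\le 2^t\big(\tfrac18+\tfrac18\big)[u]_t\,d^t+Cd\,|u| .
\]
For $d>d_0$ the left side is at most $C|u|d^t$. Therefore $\|\cL_Fu\|\le\frac12\|u\|+C|u|$. Iteration gives the second inequality in \eqref{eq:LY}.

\subsection{The peripheral spectrum}
Write $\cL=\cL_f$. By \eqref{eq:LY} the powers of $\cL$ are bounded, and by Hennion's theorem~\cite{Hennion} its essential spectral radius is less than one. Thus
\[
\cL^n=\sum_\gamma\gamma^n\Pi_\gamma+O(\sigma^n),\qquad \sigma<1,
\]
where $\gamma$ runs over finitely many eigenvalues of modulus one and the projections $\Pi_\gamma=\lim\frac1n\sum_{j<n}\gamma^{-j}\cL^j$ have finite rank. We have $|\Pi_\gamma u|\le C|u|$, so the range of $\Pi_\gamma$ is already attained on smooth densities.

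The element $\mu_*=\Pi_11$ is an invariant probability measure. For smooth $\phi$, the measure $\Pi_\gamma\phi$ is dominated by $\|\phi\|_\infty\mu_*$. Hence every peripheral eigenvector has the form $\chi\mu_*$ with $\chi\in L^\infty(\mu_*)$. The map $\chi\mapsto d f_*(\chi\mu_*)/d\mu_*$ is the adjoint of the isometry $\chi\mapsto\chi\circ f$ of $L^2(\mu_*)$. For $|\gamma|=1$ it follows that
\[
f_*(\chi\mu_*)=\gamma\chi\mu_*\quad\Longleftrightarrow\quad\chi\circ f=\bar\gamma\chi .
\]

Conversely, suppose $\chi\in L^\infty(\mu_*)$ satisfies this equation for some $\gamma$ of modulus one. Approximate $\chi$ in $L^1(\mu_*)$ by smooth functions $\phi$. The averages $\frac1n\sum_{j<n}\gamma^{-j}\cL^j(\phi\mu_*)$ converge to an element of $\ker(\cL-\gamma)$. This element is within $\|\phi-\chi\|_{L^1(\mu_*)}$ of $\chi\mu_*$ in total variation. The kernel is finite dimensional, so it contains $\chi\mu_*$.

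Taking powers of $\chi$, we see that the finite set of peripheral eigenvalues is closed under powers. It therefore consists of roots of unity. Let $p$ be a common order, and put $\Pi=\sum_\gamma\Pi_\gamma$ and $F=f^p$. Then $\cL^{pn}\to\Pi$ exponentially, and the range of $\Pi$ is
\[
\{\chi\mu_*:\chi\in L^\infty(\mu_*),\ \chi\circ F=\chi\}.
\]
Since this space has finite dimension, $\mu_*$ has finitely many $F$-ergodic components $\nu_1,\dots,\nu_k$. They form a basis of the range of $\Pi$, and $f$ permutes them.

For $\phi\in C^2$, the measure $\Pi(\phi\nu_i)$ is $F$-invariant and dominated by a multiple of $\nu_i$. Consequently
\begin{equation}\label{eq:proj}
\Pi(\phi\nu_i)=\Big(\int\phi\,d\nu_i\Big)\nu_i .
\end{equation}
Together with \eqref{eq:mult} and mollification, this proves (i). We also note that $\nu_i(x,0,1)$ is a continuous invariant density for $T^p$. So each $\nu_i$ projects to $m$.

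\subsection{Basins and exponents}
Write $\Pi1=\sum_ic_i\nu_i$. Each $\cL^j1$ is a bounded density, so
\[
\mu_*=\frac1p\sum_{j<p}\Pi\cL^j1\le C\,\Pi1 .
\]
Thus all the $c_i$ are positive.

Let $\psi_1,\dots,\psi_r$ be smooth and let $0=j_0\le j_1\le\dots\le j_r$. The integral of $\prod_a\psi_a\circ F^{j_a}$ equals $\langle\psi_r\cL^{p(j_r-j_{r-1})}\cdots\psi_1\cL^{pj_1}1,1\rangle$. Replacing each power of $\cL$ by $\Pi$ and using \eqref{eq:proj}, we obtain
\begin{equation}\label{eq:multi}
\int\prod_a\psi_a\circ F^{j_a}\,dz=\sum_ic_i\prod_a\int\psi_a\,d\nu_i+O\Big(\sum_a\sigma^{j_a-j_{a-1}}\Big).
\end{equation}

Now let $\psi:\T^2\to\R^s$ be smooth, and put $a_n=\frac1n\sum_{j<n}\psi\circ F^j$ and $b_i=\int\psi\,d\nu_i$. By \eqref{eq:multi}, every polynomial $P$ satisfies
\[
\int P(a_n)\,dz=\sum_ic_iP(b_i)+O(1/n).
\]
Take $P(a)=\prod_i|a-b_i|^2$. Then $P(a_n)\to0$ almost everywhere along the squares. The same holds along all integers, since $\psi$ is bounded. As $a_{n+1}-a_n\to0$, the sequence $a_n$ converges almost everywhere to one of the $b_i$.

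Choose $\psi$ so that the $b_i$ are distinct, and adjoin to it, one at a time, the members of a countable dense set of smooth functions. It follows that almost every point lies in the basin of some $\nu_i$. By dominated convergence, that basin has measure $c_i>0$.

Finally, a change of variables gives $\int D_n^{1-t}\,dz\le K_n(t)$, which decays exponentially. By Borel--Cantelli, $\limsup\frac1n\log D_n<0$ almost everywhere. On the basin of $\nu_i$ this limit equals $\frac1p\int\log D_p\,d\nu_i$. This proves (ii).

\subsection{Uniqueness}
Assume that $k\ge2$ and that the return map over $q$ has irrational rotation number. Put $W(x,I)=(\nu_1-\nu_2)(x,I)/\varrho(x)$. This continuous function vanishes on full circles. By \eqref{eq:L}, its value at an arc is a convex combination, with positive weights, of its values at the $F$-preimages of that arc.

The set $M\subset Z$ where $W$ attains its maximum is therefore closed and contains all $F$-preimages of its elements. Preimages under $T^p$ are dense, so $M$ contains an arc over $q$. By Denjoy's theorem we may choose a continuous coordinate on that fiber in which the return map is an irrational rotation. Then $M$ contains every arc over $q$ of some fixed length $s$. Hence
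\[
\max W=\int_0^1W(q,y,y+s)\,dy=s\,W(q,0,1)=0 .
\]
The same applies to $-W$. So $\nu_1=\nu_2$, a contradiction. This proves (iii) and completes the proof of Theorem~\ref{thm:gap}.

\section{Analysis of the backward contraction condition}\label{sec:analysis}

\subsection{The backward chain}
Consider the Markov chain $z_n=(x_n,y_n)$ on $\T^2$ that moves from $(x,y)$ to its preimage $(x',y')$ with probability
\[
\frac{\varrho(x')}{T'(x')\varrho(x)} .
\]
We write $\Ex_z$ for expectation when $z_0=z$. The transition operator preserves continuous functions. Note that $\log D_n(z_n)=\sum_{j=1}^n\varphi(z_j)$.

Let $\eta$ be a stationary probability measure. It is $f$-invariant, because $f(z_1)=z_0$. The law of $x_n$ converges to $m$ from every starting point, so $\eta$ projects to $m$. Let $\eta_x$ be its conditional measures on the fibers. Given $x_0$, the variables $(x_n)_{n\ge1}$ are independent of $y_0$. Since $x_0=Tx_1$, stationarity yields
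\begin{equation}\label{eq:equiv}
(g_x)_*\eta_x=\eta_{Tx}\qquad\text{for almost every }x .
\end{equation}
The law $\hat\eta$ of the whole path $\hat z=(z_n)_{n\ge0}$ is the natural extension of $(f,\eta)$. If $\eta$ is ergodic for the chain, it is therefore ergodic for $f$.

Let $\chi_-$ and $\chi_+$ be the minimum and maximum of $\int\varphi\,d\eta$ over stationary measures. Both are attained at ergodic ones. For arbitrary starting points, depending on $n$, any weak limit of the averaged laws of $z_1,\dots,z_n$ is stationary. Hence, as in~\cite{FK},
\begin{equation}\label{eq:FK}
\chi_--o(1)\le\frac1n\Ex_z\log D_n(z_n)\le\chi_++o(1),\qquad\text{uniformly in }z .
\end{equation}

\begin{lem}\label{lem:char}
The map $f$ is backward contracting if and only if $\chi_->0$.
\end{lem}

\begin{proof}
A path of length $n$ has probability $\varrho(x_n)/(J_n(z_n)\varrho(x_0))$. So $K_n(t)$ is comparable to $\sup_z\Ex_zD_n(z_n)^{-t}$, uniformly in $n$.

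If $\chi_->0$, then by \eqref{eq:FK} there is an $N$ with $\Ex_z\log D_N(z_N)\ge1$ for all $z$. Since $\log D_N$ is bounded, $\Ex_zD_N(z_N)^{-t}\le1-t/2$ for all $z$ when $t$ is small. The Markov property then gives $K_n(t)\to0$.

Conversely, if $K_n(t)\to0$, Jensen's inequality gives $\inf_z\Ex_z\log D_n(z_n)>0$ for large $n$. Integrating against a stationary measure shows that $\chi_->0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tri}}
Suppose that (c) fails. By Lemma~\ref{lem:char} there is an ergodic stationary measure $\eta$ with $\int\varphi\,d\eta\le0$. Its Lyapunov exponents are this number, attained in the vertical direction, and $\chi=\int\log T'\,dm>0$. Moreover $h_\eta(f)\ge h_m(T)=\chi$, so by Ruelle's inequality $h_\eta(f)=\chi$.

We use two results of Pesin theory, valid for ergodic measures of $C^2$ local diffeomorphisms of closed manifolds; see~\cite{QXZ,QZ}. The first is that almost every backward orbit has a local unstable manifold, whose preimages along that orbit have diameters tending to zero. The second is the theorem of Ledrappier and Young~\cite{LY}. It says that if the entropy equals the sum of the positive exponents, then the conditional measures of the natural extension on unstable manifolds are equivalent to volume. In our case the unstable direction is one dimensional and not vertical. So the two results give the following.
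\begin{enumerate}
\item[(U1)] For $\hat\eta$-almost every $\hat z$ there is a $C^1$ function $\gamma_{\hat z}$, defined near $x_0$ with $\gamma_{\hat z}(x_0)=y_0$, such that the preimages of its graph along $\hat z$ have diameters tending to zero.
\item[(U2)] If $\eta(G)=1$, then for $\hat\eta$-almost every $\hat z$ we have $(x,\gamma_{\hat z}(x))\in G$ for Lebesgue almost every $x$ near $x_0$.
\end{enumerate}
Recall that, given the base orbit $\hat x=(x_n)$, the point $y_0$ has law $\eta_{x_0}$. Thus for almost every $\hat x$, properties (U1) and (U2) hold for $\eta_{x_0}$-almost every $y_0$.

By \eqref{eq:equiv}, the function $(x,y)\mapsto\eta_x(\{y\})$ is $f$-invariant, hence constant almost everywhere. There are two cases.

\emph{Case 1: almost every $\eta_x$ consists of $d$ atoms of mass $1/d$.}
Apply (U2) to the set $G$ of atoms. Choose a typical $\hat x$, and take the graphs $\gamma_1,\dots,\gamma_d$ through the atoms of $\eta_{x_0}$. On a small open interval $U\ni x_0$ they are disjoint, and
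\[
\eta_x=\frac1d\sum_i\delta_{\gamma_i(x)}\qquad\text{for almost every }x\in U .
\]
For some $n$ we have $T^n(U)=\Sone$. Pushing the graphs forward by $f^n$ and using \eqref{eq:equiv}, we get the same description of $\eta_x$ near every point of $\Sone$.

The support $\Gamma$ of $\eta$ is therefore locally a union of $d$ disjoint $C^1$ graphs. The identity $g_x(\Gamma_x)=\Gamma_{Tx}$ holds almost everywhere, hence everywhere by continuity. The integral in (a) equals $d\int\varphi\,d\eta\le0$. So (a) holds.

\emph{Case 2: almost every $\eta_x$ is nonatomic.}
By Lusin's theorem there is a compact set $S\subset\Sone$ with $m(S)>1/2$ on which $\eta_x$ is nonatomic and weakly continuous. The function $(x,I)\mapsto\eta_x(I)$ is then uniformly continuous on the arcs over $S$.

Backward orbits starting in a small interval can be written as pairs $(x,\omega)$, where $\omega$ is a sequence of inverse branches. By bounded distortion, the law of the base orbit is equivalent to a product measure in these coordinates. By Birkhoff's theorem and Fubini's theorem, we can thus choose a typical $\hat x=(x_0,\omega)$ with the following property. The orbit $(x_n)$ visits $S$ with frequency $m(S)$, and for almost every $\tilde x$ near $x_0$ so does the orbit $(\tilde x_n)$ corresponding to $(\tilde x,\omega)$. We may also assume that \eqref{eq:equiv} holds along all these orbits.

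Let $0<\epsilon<1$. Choose finitely many points satisfying (U1) that cut the fiber over $x_0$ into arcs of masses $a_i\le\epsilon$. Their graphs are disjoint over a small open interval $U\ni x_0$, and they cut the fiber over $\tilde x\in U$ into arcs $I_i(\tilde x)$. Let $I_{i,n}(\tilde x)$ be the preimage of $I_i(\tilde x)$ over $\tilde x_n$. By \eqref{eq:equiv}, for almost every $\tilde x\in U$,
\[
\eta_{\tilde x}(I_i(\tilde x))-a_i=\eta_{\tilde x_n}(I_{i,n}(\tilde x))-\eta_{x_n}(I_{i,n}(x_0))\qquad\text{for all }n .
\]
By (U1), the distance in $Z$ between the two arcs on the right tends to zero. Since $m(S)>1/2$, both $x_n$ and $\tilde x_n$ lie in $S$ for infinitely many $n$. Therefore $\eta_{\tilde x}(I_i(\tilde x))=a_i$ for almost every $\tilde x\in U$.

Push the graphs forward as in Case 1. Near every point of $\Sone$ we obtain disjoint continuous graphs $\gamma_i$ that cut almost every fiber into arcs of masses $a_i\le\epsilon$. There, for $\psi\in C^1(\Sone)$ and almost every $x$,
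\[
\Big|\int\psi\,d\eta_x-\sum_ia_i\psi(\gamma_i(x))\Big|\le\epsilon\int|\psi'| .
\]
Since $\epsilon$ is arbitrary, $x\mapsto\int\psi\,d\eta_x$ has essential oscillation zero at every point. So $\eta_x$ has a weakly continuous version, and this version satisfies \eqref{eq:equiv} everywhere. Each point of a fiber lies in the interior of the union of two adjacent arcs. By weak continuity its mass is at most $2\epsilon$, hence zero. So (b) holds. \qed

\subsection{Proof of Theorem \ref{thm:generic}}
We first show that case (a) is visible on a periodic orbit.

\begin{lem}\label{lem:periodic}
If \emph{(a)} holds, then $\Gamma$ contains a periodic point $w$, of period $n$ say, with $D_n(w)\le1$.
\end{lem}

\begin{proof}
The restriction of $f$ to $\Gamma$ permutes the components of $\Gamma$, and it is expanding for the metric pulled back from the base. The function $\varphi|_\Gamma$ is Lipschitz.

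Suppose that all periodic sums of $\varphi$ on $\Gamma$ are positive. By the closing lemma and bounded distortion, the function
\[
h(z)=\inf\{\log D_n(w):n\ge0,\ w\in\Gamma,\ f^n(w)=z\}
\]
is finite and continuous on $\Gamma$. This is the usual construction of a subaction, see~\cite{CLT}. By definition, $\varphi+h-h\circ f\ge0$. The lift of $m$ to $\Gamma$ is invariant and fully supported, and the integral of $\varphi$ against it is nonpositive. Thus $\varphi=h\circ f-h$. But then all periodic sums vanish, a contradiction.
\end{proof}

Only density needs proof. Let $q$ be a periodic point of $T$ of period $\ell$. Choose a backward orbit $q=x_0,x_1,x_2,\dots$ such that $x_1$ is not periodic and $x_{n\ell}\to q$. Suppose that $y$ is a hyperbolic attracting periodic point of the return map over $q$, of period $s$. For large $n$, the maps $g^{(s\ell)}_{x_{ns\ell}}$ are uniform contractions of a fixed neighborhood of $y$ into itself. Hence the limit
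\[
y^\sharp=\lim_{n\to\infty}g^{(ns\ell)}_{x_{ns\ell}}(y_n)
\]
exists, is the same for all sequences $y_n\to y$, and depends continuously on $f$.

Let $\mathcal O_q$ be the set of $f$ such that the return map over $q$ is Morse--Smale and none of the finitely many points $y^\sharp$ is periodic for it. This set is open. It is also $C^r$ dense. Indeed, Morse--Smale circle diffeomorphisms are dense, so a perturbation near $q$ gives the first property. We then compose $g_x$ with a small rotation for $x$ near $x_1$. This rotates the points $y^\sharp$, and it changes neither the return map nor the maps $g_{x_n}$ with $n\ge2$.

By Baire's theorem, $\bigcap_q\mathcal O_q$ is dense. Let $f$ belong to it. A Morse--Smale map has no nonatomic invariant probability measure, so (b) fails. If (a) held, Lemma~\ref{lem:periodic} would give a point $(q,y)\in\Gamma$ with $y$ attracting. Choosing $y_n\in\Gamma_{x_{ns\ell}}$, we would get $y^\sharp\in\Gamma_q$. But $\Gamma_q$ is a finite invariant set, so $y^\sharp$ would be periodic. Thus (a) fails too, and $f$ is backward contracting by Theorem~\ref{thm:tri}. \qed

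\section{The proof of Theorem \ref{thm:AL}}\label{sec:AL}

\subsection{Linear cocycles}
A $C^2$ map $A:\Sone\to SL(2,\R)$ defines a map $f_A\in\mathscr S$ through its action on the projective line, parametrized by angle. Let $L(A)$ be its Lyapunov exponent with respect to $m$. If a backward orbit starts at $z_0=(x_0,[v])$ with $|v|=1$, then
\begin{equation}\label{eq:Dlinear}
D_n(z_n)=|A^n(x_n)^{-1}v|^2 .
\end{equation}

\begin{prop}\label{prop:LDT}
Suppose that $f_A$ is backward contracting. Then $L(A)>0$, the map $f_A$ has $k=1$, and $L$ is H\"older continuous on a $C^2$ neighborhood of $A$. For every $\epsilon>0$ there are $c,C>0$ such that all $\tilde A$ sufficiently close to $A$ satisfy
\begin{equation}\label{eq:LDT}
\Leb\{x:|\log\|\tilde A^n(x)\|-nL(A)|>\epsilon n\}\le Ce^{-cn},\qquad n\ge1 .
\end{equation}
\end{prop}

\begin{proof}
By Oseledets' theorem on the natural extension of $T$, an ergodic invariant measure of $f_A$ that projects to $m$ has fiber exponent $\pm2L(A)$. If $L(A)>0$, exactly one such measure has negative exponent, namely the one carried by the unstable Oseledets direction. The same holds for the iterates of $f_A$.

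Lemma~\ref{lem:char} now gives $L(A)>0$ and $\chi_-=\chi_+=2L(A)$. Theorem~\ref{thm:gap}(ii) gives $k=1$ and $L(A)=-\frac12\langle\nu_1,\varphi\rangle$. The same formula holds for nearby cocycles. H\"older continuity follows from \eqref{eq:mult} and Theorem~\ref{thm:quenched}, applied to constant sequences.

By \eqref{eq:FK} and \eqref{eq:Dlinear}, there is an $N$ such that
\[
\big|\Ex_z\log|A^N(x_N)^{-1}v|-NL(A)\big|<\epsilon N/4\qquad\text{for all }z=(x_0,[v]).
\]
By compactness this remains true with $A^N$ replaced by $\tilde A^N$, for $\tilde A$ near $A$. Split $\log|\tilde A^n(x_n)^{-1}v|$ into its increments over blocks of length $N$. These increments are bounded. By the Markov property, their conditional means are within $\epsilon N/4$ of $NL(A)$. Azuma's inequality therefore gives an exponential bound for deviations larger than $\epsilon n/2$, uniformly in $z$.

Let $x_0$ have law $m$, so that $x_n$ has law $m$ as well. Apply the bound to both coordinate vectors $v$, and use $\|B^{-1}\|=\|B\|$ for $B\in SL(2,\R)$. This gives \eqref{eq:LDT}.
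\end{proof}

\subsection{Exceptional energies}
Let $\mathcal E$ be the set of real $E$ for which $f_{A_E}$ is not backward contracting. It is closed. Together with Proposition~\ref{prop:LDT}, the next result proves Theorem~\ref{thm:AL}(i). Its proof uses inverse spectral theory at periodic orbits, in the spirit of~\cite{ADZ1}.

\begin{prop}\label{prop:countable}
If $V$ is not constant, then $\mathcal E$ is countable.
\end{prop}

\begin{proof}
Let $q$ be a periodic point of $T$ of period $\ell$, and put $M_q(E)=A_E^\ell(q)$. Its trace is a nonconstant polynomial in $E$. We discard the countably many real $E$ for which some $M_q(E)$ has a root of unity as an eigenvalue. For the remaining $E$, every $M_q(E)$ is hyperbolic or conjugate to an irrational rotation.

Fix $x_*\in\Sone$. Its preimages become dense, so $V$ takes at least three values on $T^{-j}(x_*)$ for some $j$. For each $q$ we can therefore choose three backward orbits $(x_n^i)_{n\ge0}$ of $x_*$, $i=1,2,3$, such that the sequences $(V(x_n^i))_{n\ge1}$ are pairwise different and $|x_{n\ell}^i-q|\le C\lambda^{-n\ell}$. Then
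\[
B_n^i:=A_E^\ell(x_{n\ell}^i)=M_q(E)+O(\lambda^{-n\ell}).
\]

For $\operatorname{Im}E>0$, the matrix $M_q(E)$ has an eigenvalue $\rho$ with $|\rho|>1$. Let $e$ be a corresponding eigenvector. Both continue analytically across each remaining real energy, where $|\rho|\ge1$. Near such an energy, and in the upper half plane, we define
\[
w^i(E)=\lim_{n\to\infty}\rho^{-n}B_1^i\cdots B_n^i\,e .
\]
To see that the limit exists, diagonalize $M_q(E)$. This gives
\begin{equation}\label{eq:prod}
\|B_1^i\cdots B_n^i\|\le C\max\{|\rho|,|\rho|^{-1}\}^n .
\end{equation}
Consecutive terms of the sequence then differ by $O(\lambda^{-n\ell}\max\{1,|\rho|^{-2}\}^n)$, which is summable. So $w^i$ is analytic. It is nonzero, because the same limit with the first $n_0$ factors omitted is $e+O(\lambda^{-n_0\ell})$.

For $\operatorname{Im}E>0$, the vector $w^i$ is the initial value of the solution that decays along the $i$th backward orbit. The ratio of its coordinates is thus the Weyl function
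\[
E-V(x_1^i)-\cfrac{1}{E-V(x_2^i)-\cdots}\ .
\]
Its expansion as $E\to i\infty$ determines the numbers $V(x_n^i)$ one after another. Hence $w^i\wedge w^{i'}$ does not vanish identically for $i\ne i'$, and it has only countably many real zeros. We discard these for all $q$. At each remaining energy, the three points $[w^i]\in\C\mathbb P^1$ are distinct for every $q$. We show that neither (a) nor (b) can then hold.

Suppose that (b) holds, and let $q$ be a fixed point of $T$. Since $M_q$ preserves a nonatomic measure, it is conjugate to an irrational rotation. So $\eta_q$ is the harmonic measure on the real projective line seen from the nonreal point $[e]$. The products $B_1^i\cdots B_n^i$ are bounded by \eqref{eq:prod}, and $\eta_{x_n^i}\to\eta_q$. Therefore
\[
\eta_{x_*}=\lim_n(B_1^i\cdots B_n^i)_*\eta_q ,
\]
which is the harmonic measure seen from $[w^i]$. The three points $[w^i]$ lie in the same half plane as $[e]$. They must then coincide, a contradiction.

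Suppose that (a) holds. Every $M_q$ preserves a finite set of lines, so it is hyperbolic, and the slices of $\Gamma$ have at most two points. By Lemma~\ref{lem:periodic}, there is a $q$ for which $\Gamma_q$ contains the attracting direction $[e]$. Choose vectors $e_n\to e$ with $[e_n]\in\Gamma_{x_{n\ell}^i}$. By \eqref{eq:prod} the matrices $\rho^{-n}B_1^i\cdots B_n^i$ are bounded, so $\rho^{-n}B_1^i\cdots B_n^ie_n\to w^i$. Hence $[w^i]\in\Gamma_{x_*}$ for $i=1,2,3$, again a contradiction.

By Theorem~\ref{thm:tri}, no remaining energy belongs to $\mathcal E$.
\end{proof}

\subsection{Localization}
We eliminate double resonances following the scheme of Bourgain and Schlag~\cite{BS}; see also~\cite{ADZ2}.

Cut the circle at a fixed point of $T$. The intervals mapped bijectively by $T^n$ onto the cut circle will be called $n$-cylinders. Such a cylinder $Q$ has length at most $\lambda^{-n}$. By bounded distortion, every measurable set $S$ satisfies
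\begin{equation}\label{eq:indep}
\Leb(Q\cap T^{-j}S)\le C\Leb(Q)\Leb(S),\qquad j\ge n .
\end{equation}

Fix $E_0\notin\mathcal E$ and put $\alpha=L(E_0)/2$. Let $I$ be a compact interval around $E_0$ on which \eqref{eq:LDT} holds with $\epsilon=L(E_0)/10$. Define
\[
R_N(x,E)=\min_{|v|=1}\max\{|A_E^N(T^Nx)v|,\ |A_E^N(x)^{-1}v|\}.
\]
For $P_1,P_2\in SL(2,\R)$ and a unit vector $v$, insert $vv^{\mathsf T}+v^\perp(v^\perp)^{\mathsf T}$ between the two factors of $P_2P_1$. Since $|P_1^{\mathsf T}v^\perp|=|P_1^{-1}v|$, we get
\[
\|P_2P_1\|\le|P_2v|\,\|P_1\|+\|P_2\|\,|P_1^{-1}v| .
\]
Apply \eqref{eq:LDT} at lengths $N$ and $2N$. Outside a set of exponentially small measure, it gives $R_N\ge\frac12e^{(L(E_0)-3\epsilon)N}$. Thus, after adjusting $c$ and $C$, the sets
\[
S_N(E)=\{x:R_N(x,E)<e^{\alpha N}+2\}
\]
satisfy $\Leb S_N(E)\le Ce^{-cN}$ for all $E\in I$. There is also a $b\ge\alpha$ such that $R_N$ is $e^{bN}$-Lipschitz in each of $x\in\Sone$ and $E\in I$.

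For a solution $u$ of the difference equation at energy $E$, put $U_n=(u(n),u(n-1))$. By the definition of $R_N$,
\begin{equation}\label{eq:regular}
R_N(T^{n-N}x,E)\ge e^{\alpha N}\quad\Longrightarrow\quad|U_n|\le e^{-\alpha N}\max\{|U_{n-N}|,|U_{n+N}|\}.
\end{equation}

\emph{Step 1: every energy has a good window near the origin.}
Choose integers $h\ge2$ and $J$ with $\lambda^{-h}\le e^{-b}$ and $Jc>b+1$. Let $S_N'(E)$ be the union of the $hN$-cylinders contained in $S_N(E)$. If $x\notin S_N'(E)$ and $|E'-E|\le e^{-bN}$, then $R_N(x,E')\ge e^{\alpha N}$ by the Lipschitz bound.

By \eqref{eq:indep}, the set of $x$ such that $T^{jhN}x\in S_N'(E)$ for all $0\le j<J$ has measure at most $(Ce^{-cN})^J$. Sum this over an $e^{-bN}$-net of $I$ and apply Borel--Cantelli. For almost every $x$ and all large $N$, we conclude that
\begin{equation}\label{eq:step1}
\text{for every }E\in I\text{ there is }j<J\text{ with }R_N(T^{jhN}x,E)\ge e^{\alpha N}.
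\end{equation}

\emph{Step 2: eigenvalues near the origin do not resonate farther out.}
Put $M=\lfloor\alpha N/(4b)\rfloor$. In each $N^2$-cylinder $Q$ choose a point $x_Q$. Let $\Lambda_Q$ be the set of eigenvalues in $I$ of the restrictions of $H_{x_Q}$ to the intervals $[0,n-1]$, $1\le n\le JhN$. It has $O(N^2)$ elements.

By \eqref{eq:indep}, the set of $x\in Q$ such that $T^jx\in S_M(E')$ for some $E'\in\Lambda_Q$ and some $N^2\le j\le4N^3$ has measure at most $CN^5e^{-cM}\Leb(Q)$. Sum over $Q$ and apply Borel--Cantelli. For almost every $x$ and all large $N$, with $Q$ the cylinder containing $x$,
\begin{equation}\label{eq:step2}
R_M(T^jx,E')\ge e^{\alpha M}+2\qquad\text{for all }E'\in\Lambda_Q,\ N^2\le j\le4N^3 .
\end{equation}

\emph{Step 3: polynomially bounded solutions decay.}
Let $x$ satisfy \eqref{eq:step1} and \eqref{eq:step2} for all large $N$. Let $E$ be an interior point of $I$. Suppose that the solution with $u(-1)=0$ and $u(0)=1$ satisfies $u(n)=O(n)$.

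For large $N$, \eqref{eq:step1} and \eqref{eq:regular} give an index $N\le n_1\le JhN$ with $|U_{n_1}|\le e^{-\alpha N/2}$. The truncation of $u$ to $[0,n_1-1]$ has norm at least one, and it solves the eigenvalue equation there up to the error $|u(n_1)|$. So $E$ is within $e^{-\alpha N/2}$ of an eigenvalue of the corresponding restriction of $H_x$. Replacing $x$ by $x_Q$ changes that restriction by $O(\lambda^{JhN-N^2})$. Hence there is $E'\in\Lambda_Q$ with
\[
|E-E'|\le2e^{-\alpha N/2}\le e^{-bM}.
\]
By \eqref{eq:step2}, the Lipschitz bound and \eqref{eq:regular},
\[
|U_n|\le e^{-\alpha M}\max\{|U_{n-M}|,|U_{n+M}|\},\qquad N^2+M\le n\le4N^3 .
\]
If $N^3\le n\le2N^3$, this inequality can be iterated $\lfloor n/(2M)\rfloor$ times. The result is $|U_n|\le Cn\,e^{-\alpha(n/2-M)}$. The intervals $[N^3,2N^3]$ cover all large integers, so $u$ decays exponentially.

\emph{Conclusion.}
Cover $\R\setminus\mathcal E$ by the interiors of countably many such intervals $I$. For almost every $x$, Step 3 then applies to every $E\notin\mathcal E$.

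The vector $\delta_0$ is cyclic for $H_x$. As functions of $E$, the values $u_E(n)$ of the solution in Step 3 are orthonormal for its spectral measure. So $\sum_{n\ge1}n^{-2}u_E(n)^2<\infty$ for almost every $E$ with respect to that measure, and in particular $u_E(n)=O(n)$. The spectral measure is therefore carried by the eigenvalues together with the countable set $\mathcal E$. It is thus pure point, and eigenfunctions with $E\notin\mathcal E$ decay exponentially.

It remains to consider a fixed $E\in\mathcal E$. The set of $x$ for which the difference equation has a nonzero solution tending to zero is $T$-invariant, so it has measure zero or one. In the first case, $E$ is almost surely not an eigenvalue. In the second, that solution is unique up to a scalar, by constancy of the Wronskian. Its initial value defines a measurable invariant line field, spanned by unit vectors $v(x)$. The Birkhoff sums of the bounded function $\log|A_E(x)v(x)|$ tend to $-\infty$ almost everywhere. By Kesten's theorem~\cite{Kesten}, its mean is then negative. So the solution decays exponentially for almost every $x$. Since $\mathcal E$ is countable, this completes the proof of Theorem~\ref{thm:AL}. \qed

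\end{document}
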